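# Doubling, Poincaré inequalities and subellipticity for vector fields of minimal regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Nagel–Stein–Wainger volume estimate, Jerison's Poincaré inequality and the sharp subelliptic estimate for vector fields of class $C^{s-2,1}$ that satisfy a set-valued Hörmander condition of step $s$. The brackets of length $s$ are then only bounded and measurable. More generally, for real $s\ge2$ and fields of Hölder order $s-1$, the bound $d(x,y)\le C|x-y|^{1/s}$ on the control distance is equivalent to the $H^{1/s}$ estimate, and it implies doubling and the Poincaré inequality. All three consequences of this bound fail for every lower Hölder order. We also show that the Sussmann orbits of Lipschitz vector fields are rectifiable and coincide with the subunit orbits, which answers a question of Montanari and Morbidelli.

## 1. Introduction

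### 1.1. Results

Fix a real number $s\ge2$, and write $s-1=k+\alpha$ with $k\ge0$ an integer and $0<\alpha\le1$. Let $X=(X_1,\dots,X_m)$ be vector fields of class $C^{k,\alpha}$. For integer $s$ this class is $C^{s-2,1}$; for $s=2$ it is the Lipschitz class. Our main theorem is local, so we assume that the fields are defined on $\mathbb R^n$ and have finite $C^{k,\alpha}$ norm.

A *horizontal curve of length $T$* is a Lipschitz curve $\gamma:[0,T]\to\mathbb R^n$ with $\gamma'=\sum a_jX_j(\gamma)$ and $\sum|a_j|\le1$ a.e. The control distance $d(x,y)\in[0,\infty]$ is the infimum of the lengths of horizontal curves from $x$ to $y$. Its open balls are $B(x,r)$. For another system $Y$ we write $d_Y$ and $B_Y$. Euclidean balls are $E(x,r)$, and $E(r)=E(0,r)$.

For a formal iterated bracket $I$ of length $|I|$, let $X_I$ be the corresponding field. It is continuous if $|I|<s$. If $|I|=s$, it is the a.e. defined bracket of two Lipschitz fields. For a bounded measurable field $Z$, put
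$$Z^{\rm set}(x)=\bigcap_{\rho>0}\overline{\rm co}\,\big(\text{essential range of }Z\text{ on }E(x,\rho)\big).$$
For $Z=[f,g]$ this is the set-valued bracket of Rampazzo and Sussmann [RS1], with null sets disregarded.

Consider three conditions on an open set $\Omega\subset\mathbb R^n$.

**(H)** The number $s$ is an integer, and for every $x\in\Omega$ and every covector $\xi\ne0$ there is $I$ with $|I|\le s$ and $0\notin\xi\cdot X_I^{\rm set}(x)$.

**(M)** For every compact $K\subset\Omega$ there is $C$ such that $d(x,y)\le C|x-y|^{1/s}$ whenever $x\in K$ and $|x-y|\le1/C$.

**(S)** For every compact $K\subset\Omega$ there is $C$ such that $\|u\|_{H^{1/s}}\le C(\|Xu\|_2+\|u\|_2)$ for all smooth $u$ supported in $K$.

Condition (H) says that every choice of vectors $v_I\in X_I^{\rm set}(x)$, $|I|\le s$, spans $\mathbb R^n$. By convexity, $0\notin\xi\cdot X_I^{\rm set}(x)$ means that, for one choice of sign, $\pm\xi\cdot X_I\ge c>0$ a.e. near $x$.

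Let $\Lambda(x,r)$ be the largest absolute value of a determinant of $n$ vectors chosen from
$$r^{|I|}X_I(x)\quad(|I|<s),\qquad r^se_1,\dots,r^se_n .$$

**Theorem A.** *Let $X_1,\dots,X_m\in C^{k,\alpha}$, where $k+\alpha=s-1\ge1$. Then*
$$({\rm H})\ \Longrightarrow\ ({\rm M})\ \Longleftrightarrow\ ({\rm S}).$$
*If (M) holds, then for every compact $K\subset\Omega$ and $1\le p<\infty$ there are $C,\lambda,r_0>0$ such that, for $x\in K$, $0<r\le r_0$ and $u\in C^1$,*
$$C^{-1}\Lambda(x,r)\le|B(x,r)|\le C\Lambda(x,r),\qquad |B(x,2r)|\le C|B(x,r)|,\tag{1.1}$$
$$\int_{B(x,r)}|u-u_{B(x,r)}|^p\le Cr^p\int_{B(x,\lambda r)}|Xu|^p .\tag{1.2}$$

Here $u_B$ is the mean of $u$ on $B$. By known arguments ([J], [HK], [BBP, §8]), (1.1) and (1.2) yield (1.2) with $\lambda=1$ and Sobolev inequalities. They also yield the Harnack inequality for $\sum X_i^*(a_{ij}X_j)$ with bounded measurable, uniformly elliptic $(a_{ij})$.

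**Theorem B (sharpness).** *For every $s\ge2$ and $0<\sigma<s-1$ there is a function $a$ of Hölder order $\sigma$ on $\mathbb R$ with the following properties. The fields $\partial_x$ and $a(x)\partial_z$ satisfy (M) on $\mathbb R^2$. Condition (S) fails, local doubling fails, and (1.2) fails for every $p$ and $\lambda$.*

**Theorem C (orbits).** *Let $Y_1,\dots,Y_m$ be locally Lipschitz fields on $\mathbb R^n$. Let $O(x)$ be the set of points joined to $x$ by finitely many arcs of integral curves of the $\pm Y_j$. Then $O(x)=\{y:d_Y(x,y)<\infty\}$. Moreover, for some integer $\nu$, the set $O(x)$ is countably $\nu$-rectifiable and has positive $\mathcal H^\nu$ measure.*

### 1.2. Previous results, and what is new

For smooth Hörmander fields, the volume estimate is due to Nagel, Stein and Wainger [NSW], the Poincaré inequality to Jerison [J], and the sharp estimate (S) to Rothschild and Stein [RoS]. Fefferman and Phong [FP] proved (M)$\Leftrightarrow$(S) for smooth coefficients.

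For general nonsmooth fields of step $s$, the best results that I know are the following.

* Bramanti, Brandolini and Pedroni [BBP] set out to build the theory with only the derivatives needed to state Hörmander's condition. They proved doubling for $C^{s-1}$ fields, but needed $C^{s-1,1}$ for the Poincaré inequality. They list volume estimates and doubling for Lipschitz fields as open problems.
* Montanari and Morbidelli [MM1] proved doubling, the Poincaré inequality and a subelliptic estimate for $C^{s-2,1}$ fields whose brackets of length $s$ are also continuous and Lipschitz along the $X_j$. In [MM2] they treat $C^1$ fields with $s$ horizontal derivatives. See also [Ma] for step two.
* Under a set-valued bracket condition alone, Chow's theorem and the Hölder bound on the distance from a given point were proved by Rampazzo and Sussmann [RS1] for $s=2$, and by Feleqi, Gupta and Rampazzo [FGR] for all $s$.

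Thus (H)$\Rightarrow$(M) is essentially known. We include a proof because we need uniformity in the base point.

The other assertions of Theorem A are new at this regularity. They remove a full derivative from the Poincaré inequality of [BBP], and all continuity and differentiability assumptions on the top brackets from that of [MM1]. The Poincaré inequality is new even for general $C^{s-1}$ Hörmander fields. For example, Theorem A applies to $\partial_1$ and $\partial_2+a\,\partial_3$ for any Lipschitz function $a(x_1,x_2,x_3)$ with $\partial_1a\ge1$ a.e.

Some results trade Euclidean regularity for additional structure, and are not contained in Theorem A. These include [MM2] for $s\ge3$, and results on diagonal fields [SW], equiregular structures [Ba], intrinsic graphs [CMPS] and filiform-type structures [EL].

Montanari and Morbidelli [MM3] asked whether the two kinds of orbit in Theorem C agree for Lipschitz fields, and whether a version of Sussmann's orbit theorem [Su] holds for them. Theorem C answers the first question and gives a rectifiable version of the orbit theorem. We do not prove that the orbits are manifolds.

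### 1.3. Method

The starting point is the idea behind the nonsmooth Goh condition of Angrisani and Rampazzo [AR]. Either finitely many control variations produce a map that is open for topological reasons, or there is a covector $\xi\neq0$ with $0\in\xi\cdot[f,g]^{\rm set}$ for the available brackets. Because set-valued brackets are convex, conditions on them behave well under limits.

We prove a form of this alternative for arbitrary Lipschitz systems, using currents, and apply it to blow-up limits of $X$. Openness obtained from Brouwer's theorem is stable under uniform perturbation, so it passes from the limits back to all small scales. The Poincaré inequality then follows by a variant of the argument of Lanconelli and Morbidelli [LM] that needs neither injectivity nor a lower Jacobian bound. Our constants come from compactness and are not explicit.

## 2. Lipschitz systems at unit scale

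In this section $Y=(Y_1,\dots,Y_m)$ is a system on $\mathbb R^n$ with $|Y_j|\le L$ and $\operatorname{Lip}Y_j\le L$. For a word $J=(j_1,\dots,j_N)$ and $\tau\in\mathbb R^N$, put $\|\tau\|=\sum|\tau_i|$ and
$$g_{J,\tau}=e^{\tau_NY_{j_N}}\circ\cdots\circ e^{\tau_1Y_{j_1}}.$$
We use three standard facts about ordinary differential equations.

* **(F1)** The maps $g_{J,\tau}^{\pm1}$ move points by at most $L\|\tau\|$ and have Lipschitz constant at most $e^{L\|\tau\|}$. For bounded $\tau$, the point $g_{J,\tau}(z)$ is Lipschitz in $(\tau,z)$ and in $Y$ for the uniform norm.
* **(F2)** Every horizontal curve is a uniform limit of broken integral curves of the $\pm Y_j$ with the same initial point.
* **(F3)** If $Y^i\to Y$ uniformly, $y_i\to y$ and $z_i\to z$, then $d_Y(y,z)\le\liminf d_{Y^i}(y_i,z_i)$.

Let $0<\varepsilon\le\infty$. An *$\varepsilon$-plot at $x$* is a map $F(t)=g_{J,\tau(t)}(x)$, where $t$ ranges over a compact convex body in some Euclidean space, $\tau$ is affine, and $\|\tau(t)\|<\varepsilon$. Let $\nu(x,\varepsilon)$ be the largest rank of the differential of an $\varepsilon$-plot at $x$, at an interior point of differentiability. We say that $Y$ has *full rank at $x$* if $\nu(x,\varepsilon)=n$ for every $\varepsilon>0$.

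### 2.1. An invariant set

In the smooth case, a plot of maximal rank parametrizes an invariant submanifold [Su]. We replace that submanifold by the support of a current.

Let $D\subset\mathbb R^\nu$ be a closed ball centred at $0$, with $\nu\ge1$, and let $F:D\to\mathbb R^n$ be Lipschitz. Let $S_F\subset F(D)$ be the support of the current $F_\#[D]:\omega\mapsto\int_DF^*\omega$. We use the basic properties of Lipschitz push-forwards of normal currents [Fe, 4.1.14, 4.1.25].

**Lemma 2.1.**

(a) *If $g$ is a bi-Lipschitz homeomorphism of $\mathbb R^n$, then $S_{g\circ F}=g(S_F)$.*

(b) *Let $H:[0,1]\times D\to\mathbb R^n$ be Lipschitz, with $\operatorname{rank}DH\le\nu$ a.e. Then $S_{H(0,\cdot)}$ and $S_{H(1,\cdot)}$ coincide outside $H([0,1]\times\partial D)$.*

(c) *Suppose that $F$ is differentiable at $0$ with rank $\nu$. Put $y=F(0)$ and $\Pi=\operatorname{im}DF(0)$. After shrinking $D$, we have $y\in S_F\setminus F(\partial D)$, $\mathcal H^\nu(F(D))>0$, and*
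$$\operatorname{dist}(z-y,\Pi)=o(|z-y|)\quad\text{as }z\to y,\ z\in S_F.\tag{2.1}$$

*Proof.* (a) Push-forwards compose, and $\operatorname{spt}g_\#T\subset g(\operatorname{spt}T)$. Apply this to $g$ and to $g^{-1}$.

(b) The pull-back by $H$ of every $(\nu+1)$-form vanishes a.e., so $H_\#[[0,1]\times D]=0$. Taking boundaries shows that $H(1,\cdot)_\#[D]-H(0,\cdot)_\#[D]$ is supported in $H([0,1]\times\partial D)$.

(c) Choose a linear map $\pi:\mathbb R^n\to\mathbb R^\nu$ with $\pi DF(0)=\mathrm{id}$, and set $f=\pi(F-y)$. Shrink $D$ so that $|f(t)-t|\le|t|/2$. Then $|F(t)-y|\ge c|t|$, which gives $y\notin F(\partial D)$ and (2.1). The map $f$ has degree one at all points near $0$. In particular $\mathcal H^\nu(F(D))>0$.

For small $\eta>0$, take a smooth function $\varphi$ of integral one supported in $\{|t|<\eta\}$. Take a cutoff $\chi$ equal to $1$ on $E(y,3\eta\operatorname{Lip}F)$ and supported in twice that ball. If $\varphi(f(t))\ne0$, then $|t|\le2\eta$, so $\chi(F(t))=1$. Hence the form $\omega=\chi(z)\varphi(\pi(z-y))\,d\pi_1\wedge\dots\wedge d\pi_\nu$ satisfies
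$$\int_DF^*\omega=\int_D\varphi(f)\det Df=1 .$$
Since $\eta$ is arbitrarily small, $y\in S_F$. ∎

**Proposition 2.2.** *Let $\varepsilon<\infty$ and $\nu=\nu(x,\varepsilon)$. There are a compact set $S\subset\overline{E(x,L\varepsilon)}$ with $\mathcal H^\nu(S)<\infty$, a point $y\in S$, a ball $U$ about $y$, and a $\nu$-dimensional subspace $\Pi$, with the following properties. Relation (2.1) holds on $S$, and every horizontal curve in $U$ that starts in $S$ stays in $S$.*

*Proof.* If $\nu=0$, then all $Y_j(x)$ vanish, and we take $S=\{x\}$. Otherwise, restrict an $\varepsilon$-plot of rank $\nu$ to a suitable $\nu$-dimensional ball. This gives an $\varepsilon$-plot $F:D\to\mathbb R^n$ as in Lemma 2.1(c). Put $S=S_F$.

There are $\delta>0$ and a ball $U$ about $y$ such that, for all $j$ and $|\sigma|\le\delta$, the map
$$H(\theta,t)=e^{\theta\sigma Y_j}F(t),\qquad(\theta,t)\in[0,1]\times D,$$
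is an $\varepsilon$-plot and $H([0,1]\times\partial D)$ misses $U$. By the definition of $\nu$, $\operatorname{rank}DH\le\nu$ a.e. Lemma 2.1(a),(b) give
$$e^{\sigma Y_j}(S)\cap U=S\cap U .$$
So broken integral curves in $U$ that start in $S$ stay in $S$. Since $S$ is closed, (F2) extends this to all horizontal curves in $U$. ∎

**Proof of Theorem C.** Multiplying the fields by a positive smooth function changes neither kind of orbit. So we may assume that they are bounded and globally Lipschitz. Put $\nu=\nu(x,\infty)$. If $\nu=0$, both orbits equal $\{x\}$.

Otherwise take a plot $F$ at $x$ and $y=F(0)$ as in Lemma 2.1(c). Then $\mathcal H^\nu(O(x))>0$. For $z\in O(x)$, choose a composition of flows $g$ with $g(y)=z$. The map $F_z=g\circ F$ is a plot at $x$. The set $S_z=S_{F_z}\subset O(x)$ contains $z$, and $z\notin F_z(\partial D)$.

The proof of Proposition 2.2, applied to $F_z$, shows that sufficiently short horizontal curves from $z$ stay in $S_z$. Thus every set $O(x)$ is open for $d_Y$. These sets partition $\mathbb R^n$, and horizontal curves are $d_Y$-continuous. So no horizontal curve leaves $O(x)$, which proves the first assertion.

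Now fix $J$ and $\tau^0$, and let $z=g_{J,\tau^0}(x)$. For $\tau$ near $\tau^0$, apply Lemma 2.1(a),(b) to the plot
$$H(\theta,t)=g_{J,\tau^0+\theta(\tau-\tau^0)}\circ g_{J,\tau^0}^{-1}\circ F_z(t).$$
It follows that $g_{J,\tau}g_{J,\tau^0}^{-1}(S_z)$ and $S_z$ coincide in a fixed neighbourhood of $z$. Hence $g_{J,\tau}(x)\in S_z$ for all $\tau$ near $\tau^0$. There are countably many words, and each parameter space is covered by countably many such neighbourhoods. So countably many of the sets $S_z\subset F_z(D)$ cover $O(x)$. ∎

### 2.2. Two criteria for full rank

The following formula is due to Rampazzo and Sussmann [RS2]. We recall the proof.

**Lemma 2.3.** *Let $Z_1,Z_2$ be bounded Lipschitz fields, and let $c_t=e^{-tZ_2}e^{-tZ_1}e^{tZ_2}e^{tZ_1}$. Then, for every $z$,*
$$\operatorname{dist}\big(c_t(z)-z,\ t^2[Z_1,Z_2]^{\rm set}(z)\big)=o(t^2).$$

*Proof.* For smooth fields put $Z=(e^{tZ_1})^*Z_2$. Then $c_t=e^{-tZ_2}e^{tZ}$ and $Z-Z_2=\int_0^t(e^{aZ_1})^*[Z_1,Z_2]\,da$. Differentiating $e^{-bZ_2}e^{bZ}(z)$ in $b$ gives
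$$c_t(z)-z=\int_0^t\!\!\int_0^tA(a,b)\,[Z_1,Z_2](q(a,b))\,da\,db,$$
where $|A-\mathrm{Id}|+|q-z|\le Ct$. The constant depends only on the Lipschitz norms.

Apply this to the mollifications of $Z_1,Z_2$ at scale $\sigma$. Their bracket differs from the mollification of $[Z_1,Z_2]$ by $O(\sigma)$. Letting $\sigma\to0$, we find that $t^{-2}(c_t(z)-z)$ is within $O(t)$ of the closed convex hull of the essential range of $[Z_1,Z_2]$ on $E(z,2Ct)$. These compact sets decrease to $[Z_1,Z_2]^{\rm set}(z)$. ∎

**Proposition 2.4.** *The system $Y$ has full rank at $x$ if either of the following holds.*

(a) *$|B_Y(z,\delta)|>0$ for all $z$ near $x$ and all $\delta>0$.*

(b) *For an integer $s\ge2$, $Y$ is of class $C^{s-2,1}$ and satisfies (H) near $x$.*

*Proof.* Otherwise $\nu(x,\varepsilon)<n$ for all small $\varepsilon$. Take $S,y,U,\Pi$ from Proposition 2.2, with $\varepsilon$ so small that the hypothesis holds at $y$. Small balls $B_Y(y,\delta)$ lie in the null set $S$, which contradicts (a).

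Assume (b). Say that a Lipschitz field *preserves $S$* if its integral curves in $U$ that meet $S$ lie in $S$. We claim that $Y_I$ preserves $S$ whenever $|I|\le s-1$. This holds for $|I|=1$. Let $I=[I',I'']$ with $|I|\le s-1$, and assume the claim for $I'$ and $I''$. The field $Y_I$ is Lipschitz. Lemma 2.3, applied to $Y_{I'},Y_{I''}$ in both orders, gives
$$\operatorname{dist}(z\pm hY_I(z),S)=o(h)\quad\text{as }h\downarrow0,\qquad z\in S\cap U .$$
By the Bony–Brezis theorem [Br], this tangency condition implies that $Y_I$ preserves $S$. The claim follows.

Let $\xi\ne0$ annihilate $\Pi$. By (2.1), $\xi\cdot(z-y)=o(|z-y|)$ on $S$. Hence $\xi\cdot Y_j(y)=0$ for all $j$. If $I=[I',I'']$ and $|I|\le s$, the commutator $c_t$ of the flows of $Y_{I'}$ and $Y_{I''}$ satisfies $c_t(y)\in S$ and $|c_t(y)-y|=O(t^2)$. So $\xi\cdot(c_t(y)-y)=o(t^2)$, and Lemma 2.3 gives the Goh-type condition
$$0\in\xi\cdot Y_I^{\rm set}(y)\qquad\text{for all }|I|\le s .$$
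This contradicts (H). ∎

### 2.3. A stable Poincaré inequality

**Proposition 2.5.** *Let $Y$ have full rank at $0$, and let $0<\rho\le1$ and $1\le p<\infty$. There are $\eta,C>0$ such that every system $Y'$ with the same bound $L$ and with $\sup|Y'-Y|\le\eta$ satisfies*
$$E(\eta)\subset B_{Y'}(0,\rho),\qquad \iint_{E(\eta)^2}|v(z)-v(w)|^p\,dz\,dw\le C\int_{B_{Y'}(0,\rho)}|Y'v|^p\quad(v\in C^1).\tag{2.2}$$

*Proof.* Choose a $(\rho/4)$-plot $F(t)=g_{J,\tau(t)}(0)$ on $D=\overline{E(\delta)}\subset\mathbb R^n$, with $A=DF(0)$ invertible. Put $y=F(0)$. Shrink $\delta$ so that $|A^{-1}(F(t)-y)-t|\le\delta/2$ on $D$, and let $\kappa=\delta/(4\|A^{-1}\|)$.

Suppose that $F':D\to\mathbb R^n$ is continuous, $|F'-F|\le\kappa$, and $|w-y|\le\kappa$. Then $t\mapsto t-A^{-1}(F'(t)-w)$ maps $D$ into itself. By Brouwer's theorem, $F'(D)\supset E(y,\kappa)$.

Write $g'$ for compositions of flows of $Y'$. By (F1), if $\eta$ is small, the preceding statement applies to $F'(t)=g'_{J,\tau(t)}(z)$ for every $z\in E(\eta)$. Also $g'_{J,\tau(0)}(E(\eta))\subset E(y,\kappa)$. Put $G_t=(g'_{J,\tau(0)})^{-1}\circ g'_{J,\tau(t)}$. Then
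$$\{G_t(z):t\in D\}\supset E(\eta)\qquad\text{for every }z\in E(\eta).$$
Each $G_t$ is a composition of flows of total time less than $\rho/2$. Taking $z=0$ gives $E(\eta)\subset B_{Y'}(0,\rho/2)$.

The maps $t\mapsto G_t(z)$ are uniformly Lipschitz. So the area formula gives
$$\int_{E(\eta)}|v(z)-v(w)|^p\,dw\le C\int_D|v(z)-v(G_t(z))|^p\,dt .$$
Fix $t$, and let $\gamma_\theta(z)$, $0\le\theta\le T<\rho/2$, be the broken integral curve from $z$ to $G_t(z)$. Each map $\gamma_\theta$ is $e^L$-bi-Lipschitz and sends $E(\eta)$ into $B_{Y'}(0,\rho)$. Therefore
$$\int_{E(\eta)}|v(z)-v(G_t(z))|^p\,dz\le\int_0^T\!\!\int_{E(\eta)}|Y'v|^p(\gamma_\theta(z))\,dz\,d\theta\le e^{nL}\int_{B_{Y'}(0,\rho)}|Y'v|^p .$$
Integrating in $t$ completes the proof. ∎

**Corollary 2.6.** *Let $Y^{x,r}$, for $x\in K$ and $0<r\le1$, be systems with a common bound $L$. Suppose that every sequence $(x_i,r_i)$ with $r_i\to0$ has a subsequence along which these systems converge uniformly to a system of full rank at $0$. Then, given $\rho$ and $p$, there is $N$ such that (2.2) holds for $Y'=Y^{x,r}$, with $\eta=1/N$ and $C=N$, whenever $x\in K$ and $r\le1/N$.*

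*Proof.* Otherwise choose a counterexample $(x_N,r_N)$ for every $N$. Pass to a subsequence as in the hypothesis and apply Proposition 2.5 to its limit. Since (2.2) persists when $\eta$ decreases and $C$ increases, we get a contradiction for large $N$. ∎

## 3. Rescaling

We use the scaling theorem for smooth fields. It originates in [NSW] and [TW, §4]. The uniform version below follows from [St, Theorem 4.1], or from [SS, §4], after a dilation of the domain.

**Scaling theorem.** *Let $Z_1,\dots,Z_q$ be smooth fields on $E(x,1)$ that span $\mathbb R^n$ at every point and satisfy $[Z_a,Z_b]=\sum_cc_{ab}^cZ_c$. Suppose that, for each $l$, the $C^l$ norms of the $Z_a$ and $c_{ab}^c$ are at most $M_l$. Then there is a diffeomorphism $\Phi$ of $E(1)$ onto an open subset of $E(x,1)$, with $\Phi(0)=x$, such that on $E(1)$*
$$\|\Phi^*Z_a\|_{C^l}\le C_l,\qquad\max_{a_1,\dots,a_n}|\det(\Phi^*Z_{a_1},\dots,\Phi^*Z_{a_n})|\ge c>0.$$
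*The constants depend only on $n$, $q$ and $(M_l)$.*

Fix $x$ and $0<r\le1$. As in [BBP], we use Taylor approximation. Let $P_j$ be the Taylor polynomial of $X_j$ of degree $k$ at $x$. The $P_j$ need not satisfy Hörmander's condition, so we add small coordinate fields. Put
$$W_I=r^{|I|}P_I\quad(|I|<s),\qquad V_l=r^s\partial_l\quad(1\le l\le n).$$
If $|I|+|I'|<s$, then $[W_I,W_{I'}]$ belongs to this family. If $|I|+|I'|\ge s$, then
$$[W_I,W_{I'}]=r^{|I|+|I'|-s}\sum_l[P_I,P_{I'}]^l\,V_l .$$
Also $[V_l,W_I]=r^{|I|}\sum_{l'}(\partial_lP_I^{l'})V_{l'}$, and the $V_l$ commute. So the scaling theorem applies, with constants independent of $x$ and $r$. Let $\Phi=\Phi_{x,r}$ be the resulting map, and write
$$\widetilde W_I=\Phi^*W_I,\qquad\widetilde V_l=\Phi^*V_l,\qquad Y_j=\Phi^*(rX_j).$$

**Lemma 3.1.** *Uniformly in $x$ and $r$, the following hold.*

(a) *The map $\Psi=(\Phi-x)/r$ is bounded in every $C^l$. In particular, $\Phi(E(1))\subset E(x,Cr)$.*

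(b) *$C^{-1}\Lambda(x,r)\le|\det D\Phi|\le C\Lambda(x,r)$ on $E(1)$.*

(c) *The fields $Y_j$ are bounded in $C^{k,\alpha}(E(1))$.*

*Proof.* List the $W_I$ and $V_l$ as $Z_a$. By the scaling theorem, $\partial_i=\sum_ab_i^a\,\Phi^*Z_a$ with coefficients bounded in every $C^l$. Hence $\partial_i\Phi=\sum_ab_i^a\,Z_a\circ\Phi$. Every $C^l$ norm of $Z_a$ on $E(x,1)$ is $O(r)$, so (a) follows by induction.

The identity
$$(\Phi^*Z_a)\log|\det D\Phi|=(\operatorname{div}Z_a)\circ\Phi-\operatorname{div}\Phi^*Z_a$$
shows that $\log|\det D\Phi|$ has bounded gradient. At the origin, $|\det D\Phi|$ is comparable to the largest determinant of $n$ of the vectors $Z_a(x)$. This equals $\Lambda(x,r)$, because $P_I(x)=X_I(x)$ for $|I|<s$. This proves (b).

Put $R_j(w)=r^{1-s}(X_j-P_j)(x+rw)$. Since $k+\alpha=s-1$, these functions are uniformly bounded in $C^{k,\alpha}$ on bounded sets. We have
$$Y_j=\widetilde W_j+\sum_l(R_j^l\circ\Psi)\,\widetilde V_l,\tag{3.1}$$
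which proves (c). ∎

To apply Section 2, we multiply all pulled-back fields by a fixed cutoff in $C_c^\infty(E(1))$ equal to $1$ on $E(3/4)$, and keep the notation. Let $L\ge1$ be a common bound for their sizes and Lipschitz constants, and put $\rho_0=1/(4L)$.

Horizontal curves of length at most $\rho_0$ that start in $E(1/2)$ stay in $E(3/4)$. By uniqueness for differential equations, $\Phi$ identifies them with the curves of the original fields that have the same controls. In particular,
$$\Phi(B_Y(0,\rho))=B(x,\rho r)\qquad(0<\rho\le\rho_0).\tag{3.2}$$

Now let $x_i\to x_\infty$ and $r_i\to0$. Along a subsequence, the fields $\widetilde W_I,\widetilde V_l$ converge smoothly to fields $\widehat W_I,\widehat V_l$. The $Y_j$ converge in $C^k$ to fields $\widehat Y_j\in C^{k,\alpha}$. On $E(3/4)$, the $\widehat W_I$ are the brackets of $\widehat W_1,\dots,\widehat W_m$, and
$$\text{the vectors }\widehat W_I(y),\ \widehat V_l(y)\text{ span }\mathbb R^n.\tag{3.3}$$

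**Proposition 3.2.** (a) *The system $(\widehat W_j,\widehat V_l)_{j,l}$ has full rank at $0$.*

(b) *If $x_\infty\in\Omega$ and $X$ satisfies (M) or (H), then $\widehat Y$ has full rank at $0$.*

*Proof.* By (3.3), the smooth system in (a) satisfies Hörmander's condition on $E(3/4)$. We use Krener's form of Chow's theorem [K]. For $y\in E(1/4)$ and $\delta>0$, there are fields $Z_1,\dots,Z_n$ of this system such that
$$\{e^{t_nZ_n}\cdots e^{t_1Z_1}y:\ \max|t_a|<\delta\}\tag{3.4}$$
has nonempty interior. Proposition 2.4(a) gives (a). In the proof of (b) we omit the index $i$.

*Assume (M).* Let $y\in E(1/2)$ and $z=\Phi(y)$, and let $|t|$ be small. We have $|e^{tV_l}z-z|=|t|r^s$. Since $|rX_j-W_j|\le Cr^s$ on $\Phi(E(1))$, Gronwall's inequality gives
$$|e^{tW_j}z-e^{trX_j}z|\le C|t|r^s .$$
So (M) implies $d(z,e^{tZ}z)\le Cr|t|^{1/s}$ for every $Z\in\{W_j,V_l\}$. Pull this back by $\Phi$ and pass to the limit using (F3). For small $|t|$ we obtain
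$$d_{\widehat Y}(y,e^{t\widehat Z}y)\le C|t|^{1/s}.$$
Thus every $d_{\widehat Y}$-ball centred in $E(1/4)$ contains a set of the form (3.4). Proposition 2.4(a) applies.

*Assume (H).* We show that $\widehat Y$ satisfies (H) on $E(1/2)$; then Proposition 2.4(b) applies. Let $M=r^s(D\Phi)^{-1}$ be the matrix with columns $\widetilde V_l$, and let $\widehat M$ be its limit. For $|I|\le s$,
$$Y_I=r^{|I|-s}\,M\,(X_I\circ\Phi)\quad\text{a.e. on }E(1/2).\tag{3.5}$$
If $|I|<s$, then $Y_I\to\widehat Y_I$ uniformly. Multiplying (3.5) by $r^{s-|I|}$ and passing to the limit gives
$$\widehat M(y)X_I(x_\infty)=0\qquad(|I|<s).\tag{3.6}$$
Also $|X_I-P_I|\le Cr^{s-|I|}$ on $\Phi(E(1))$. So $Y_I-\widetilde W_I$ is $M$ times a bounded vector, and
$$\widehat Y_I(y)-\widehat W_I(y)\in\operatorname{im}\widehat M(y)\qquad(|I|<s).\tag{3.7}$$

Fix $y\in E(1/2)$. It suffices to consider a covector $\xi\ne0$ that annihilates every $\widehat Y_I(y)$ with $|I|<s$. By (3.3) and (3.7), the covector $\zeta=\xi\widehat M(y)$ is nonzero. By (3.6), it annihilates every $X_I(x_\infty)$ with $|I|<s$. So (H) provides a bracket $I$ of length $s$, and a sign, such that $\pm\zeta\cdot X_I\ge c>0$ a.e. near $x_\infty$.

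By (3.5), $\pm\xi\cdot Y_I\ge c/2$ a.e. on a fixed neighbourhood of $y$, for all large $i$. The field $Y_I$ is the bracket of two fields that converge uniformly with bounded Lipschitz constants. Hence $Y_I\to\widehat Y_I$ weak-$*$ in $L^\infty$, and $\pm\xi\cdot\widehat Y_I\ge c/2$ a.e. near $y$. ∎

## 4. Volume and the Poincaré inequality

Assume (M) or (H), and let $K\subset\Omega$ be compact. By Proposition 3.2(b), Corollary 2.6 applies to the systems $Y$, with $\rho=\rho_0$. Take $N$ from that corollary, and put $c=\min\{\rho_0,1/(LN)\}$. By (3.2),
$$B(x,cr)\subset\Phi_{x,r}(E(1/N))\subset B(x,r)\qquad(x\in K,\ r\le1/N).\tag{4.1}$$

Straight segments are horizontal for the $V_l$, and the $\widetilde V_l$ are bounded. So $\Phi(E(1/N))$ contains $E(x,c'r^s)$ for a fixed $c'>0$. Together with (4.1), this proves (H)$\Rightarrow$(M).

The definition of $\Lambda$ gives
$$\delta^{ns}\Lambda(x,r)\le\Lambda(x,\delta r)\le\Lambda(x,r)\qquad(0<\delta\le1).\tag{4.2}$$
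Now (1.1) follows from (4.1), (4.2) and Lemma 3.1(b).

For (1.2), put $B=B(x,cr)$ and $v=u\circ\Phi$. On $E(3/4)$ we have $Y_jv=r(X_ju)\circ\Phi$. Using (1.1), (4.1), Lemma 3.1(b) and (2.2), we get
$$\begin{aligned}\int_B|u-u_B|^p&\le\frac1{|B|}\iint_{B^2}|u(z)-u(w)|^p\le C\Lambda(x,r)\iint_{E(1/N)^2}|v(z)-v(w)|^p\\&\le C\Lambda(x,r)\int_{B_Y(0,\rho_0)}|Yv|^p\le Cr^p\int_{B(x,r)}|Xu|^p .\end{aligned}$$
This is (1.2) with $\lambda=1/c$.

## 5. The subelliptic estimate

In this section $\|\cdot\|$ is the norm of $L^2(\mathbb R^n)$.

### 5.1. (M) implies (S)

Let $K'\subset\Omega$ be a compact neighbourhood of $K$. We first show that, for smooth $v$ and small $|h|$,
$$\int_{K'}|v(x+h)-v(x)|^2\,dx\le C|h|^{2/s}\|Xv\|^2.\tag{5.1}$$
By (M), we can choose $r=C|h|^{1/s}$ so that $d(x,x+h)<r$ on $K'$. Let $\{x_i\}$ be a maximal $r$-separated subset of $K'$ for $d$. If $x\in K'\cap B(x_i,r)$, then both $x$ and $x+h$ lie in $B_i=B(x_i,2r)$. So the integral over $K'\cap B(x_i,r)$ is at most
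$$4\int_{B_i}|v-v_{B_i}|^2\le Cr^2\int_{B(x_i,2\lambda r)}|Xv|^2 .$$
By doubling, the balls $B(x_i,2\lambda r)$ have bounded overlap. Summing proves (5.1).

Let $\Delta_l$ be the usual smooth Littlewood–Paley operators, with frequencies in $2^{l-1}\le|\xi|\le2^{l+1}$. Let $u$ be smooth and supported in $K$. By Plancherel's theorem,
$$\|\Delta_lu\|^2\le C\sum_{i=1}^n\|\Delta_lu(\cdot+2^{-l}e_i)-\Delta_lu\|^2 .$$
The kernel of $\Delta_l$ decays rapidly, so the complement of $K'$ contributes at most $C2^{-2l}\|u\|^2$ to the right side. For large $l$, (5.1) therefore gives
$$2^{2l/s}\|\Delta_lu\|^2\le C\|X\Delta_lu\|^2+C2^{-l}\|u\|^2.\tag{5.2}$$

We use the Calderón–Coifman–Meyer commutator theorem [CM]. It states that if $A$ has a symbol in $S^1_{1,0}$ and $a$ is Lipschitz, then $\|[a,A]u\|\le C\|a\|_{C^{0,1}}\|u\|$, where $C$ depends only on the symbol bounds.

The finite sums $T=\sum\pm\Delta_l$ have symbols uniformly bounded in $S^0_{1,0}$, and
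$$[a\partial_i,T]u=[a,T\partial_i]u+T((\partial_ia)u).$$
Hence $\|[X_j,T]u\|\le C\|u\|$. Averaging the square over the signs gives $\sum_l\|[X_j,\Delta_l]u\|^2\le C\|u\|^2$. Consequently
$$\sum_l\|X\Delta_lu\|^2\le C(\|Xu\|^2+\|u\|^2).$$
Summing (5.2) proves (S).

### 5.2. (S) implies (M)

Let $x$ range over a compact subset of $\Omega$, and let $r$ be small. Let $A(x,r)$ be the control ball of radius $1$ about $x$ for the system $(rX_j,r^s\partial_l)$. We claim that
$$|A(x,r)|\ge c\Lambda(x,r).\tag{5.3}$$
Indeed, by (3.1), for a small fixed $\rho$ the map $\Phi$ sends the ball of radius $\rho$ about $0$ for $(\widetilde W_j,\widetilde V_l)$ into $A(x,r)$. By Proposition 3.2(a) and Corollary 2.6, that ball contains a Euclidean ball of fixed radius. Lemma 3.1(b) gives (5.3).

**Step 1: a test function.** Let $0<\delta\le\rho_0/2$, to be fixed below. The constants $c$ and $C$ will not depend on $\delta$. Let $\rho_0\,\theta(y)$ be the control distance from $x$ to $y$ for the system $(rX_j,\delta r^s\partial_l)$. The function $\theta$ is Lipschitz in the Euclidean sense, and $|X_j\theta|\le1/(\rho_0r)$ a.e.

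We have $\{\theta<1\}\subset\Phi(E(1))$. Since $s\ge2$, we also have $A(x,\delta r)\subset\{\theta<1/2\}$. By Lemma 3.1(b), (5.3) and (4.2),
$$|\{\theta<1/2\}|\ge c\,\delta^{ns}|\{\theta<1\}| .$$
Put
$$\mu=ns\log(1/\delta),\qquad u=(e^{-\mu\theta}-e^{-\mu})_+ .$$
Then $\mu\ge2$, and $u\ge\frac12e^{-\mu/2}$ on $\{\theta<1/2\}$. Hence
$$e^{-2\mu}|\{\theta<1\}|\le Ce^{-\mu}|\{\theta<1/2\}|\le C\|u\|^2 .$$
Since $|Xu|\le C\mu r^{-1}(u+e^{-\mu}\mathbf 1_{\{\theta<1\}})$, it follows that $\|Xu\|\le C\mu r^{-1}\|u\|$.

By mollification, (S) applies to $u$. Therefore
$$\|u(\cdot+h)-u\|\le C|h|^{1/s}\|u\|_{H^{1/s}}\le C\mu|h|^{1/s}r^{-1}\|u\| .$$
Set $\kappa=c\mu^{-s}$ with $c$ small. For $|h|\le\kappa r^s$, the right side is at most $\|u\|$. So $u$ and $u(\cdot+h)$ are not orthogonal, and there is $y$ with $\theta(y)<1$ and $\theta(y+h)<1$.

**Step 2: an approximate displacement by $h$.** Take controls of duration less than $\rho_0$ that lead from $x$ to $y$ and from $x$ to $y+h$. Delete their $\partial_l$ components, and let $g_1,g_2$ be the flow maps of the remaining time-dependent fields $\sum a_j(t)\,rX_j$. Gronwall's inequality gives
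$$|g_1(x)-y|+|g_2(x)-y-h|\le C\delta r^s,\qquad\operatorname{Lip}(g_1^{-1}-\mathrm{id})\le Cr .$$
The point $z=g_1^{-1}(g_2(x))$ satisfies $d(x,z)\le2r$. Writing $z-x=g_1^{-1}(g_2(x))-g_1^{-1}(g_1(x))$, we obtain
$$|z-x-h|\le C(\delta+\kappa r)r^s .$$
Now $\delta/\kappa=C\delta\log^s(1/\delta)\to0$ as $\delta\to0$. Fix $\delta$ small, and then restrict $r$, so that the last bound is at most $\kappa(r/2)^s$.

We have proved the following statement, uniformly on compact subsets of $\Omega$. If $|w-x|\le\kappa r^s$, there is $z$ with $d(x,z)\le2r$ and $|w-z|\le\kappa(r/2)^s$.

**Step 3: iteration.** Apply this statement with radii $r,r/2,r/4,\dots$, working in a compact neighbourhood of $K$. We obtain points $z_i\to w$ with $d(x,z_i)\le4r$. By (F3), $d(x,w)\le4r$ whenever $|w-x|\le\kappa r^s$. This is (M), and Theorem A is proved. ∎

## 6. Proof of Theorem B

Choose $\beta>1$ with $\beta\sigma<s-1$. Choose $\varphi\in C_c^\infty(-1,1)$ with $0\le\varphi\le1$ and $\varphi(0)=1$. Put $\rho_l=2^{-l}$, and take $l_0$ such that $\rho_l^\beta\le\rho_l/12$ for $l\ge l_0$. Define
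$$a=\sum_{l\ge l_0}a_l,\qquad a_l(x)=\rho_l^{s-1}\sum_{j\in\mathbb Z}\varphi\Big(\frac{x-j\rho_l}{\rho_l^\beta}\Big).$$
The Hölder norm of order $\sigma$ of $a_l$ is $O(\rho_l^{s-1-\beta\sigma})$. These norms are summable, so $a$ has Hölder order $\sigma$.

**(M) holds.** To move vertically by a small amount $h$, choose $l$ with $\rho_l^s\le|h|<2^s\rho_l^s$. Move horizontally to a nearest point of $\rho_l\mathbb Z$, where $a\ge\rho_l^{s-1}$. Then move vertically, and return. The total length is at most $C|h|^{1/s}$.

**The Poincaré inequality fails.** The distance from $1/3$ to $\rho_l\mathbb Z$ is $\rho_l/3$. So the support of $a_l$ meets $I_r=(1/3-r,1/3+r)$ only if $\rho_l<4r$. On $I_r$ we therefore have $a\le Cr^{s-1}$, and
$$|I_r\cap\{a\ne0\}|\le C\sum_{\rho_l<4r}\frac r{\rho_l}\rho_l^\beta\le Cr^\beta .$$
Thus
$$\int_{I_r}a^p\le Cr^{p(s-1)+\beta}.\tag{6.1}$$
The ball $B((1/3,0),r)$ lies in $I_r\times(-Cr^s,Cr^s)$. By (M), it contains $I_{cr}\times(-cr^s,cr^s)$. For $u=z$, the left side of (1.2) is at least $cr^{1+s+ps}$. By (6.1), the right side is at most $C_\lambda r^{\beta+s+ps}$. Since $\beta>1$, (1.2) fails as $r\to0$.

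**(S) fails.** Take
$$u=\varphi\big((x-1/3)/r\big)\,\varphi(z)\,e^{i\tau z},\qquad\tau=r^{-s-(\beta-1)/2}.$$
By (6.1), $\|Xu\|_2^2+\|u\|_2^2\le Cr^{-1}$. On the other hand, $\|u\|_{H^{1/s}}^2\ge cr\tau^{2/s}=cr^{-1-(\beta-1)/s}$.

**Doubling fails.** For large $l$, take $q\in\rho_l\mathbb Z$ with $|q-1/3|=\rho_l/3$. Choose $l'$ with $12\rho_l^\beta\le\rho_{l'}<24\rho_l^\beta$, and put $r=\rho_{l'}/6$. Then $r/\rho_l\to0$. Every $a_i$ with $i<l'$ vanishes on $(q+r,q+3r)$, for the following reasons.

* If $l\le i<l'$, this interval is at distance at least $r>\rho_i^\beta$ from $\rho_i\mathbb Z$.
* If $i<l$, its distance from $\rho_i\mathbb Z$ is at least $\rho_i/6-3r\ge\rho_i/12\ge\rho_i^\beta$.

So $a\le Cr^{s-1}$ on this interval. For $w=(q+2r,0)$ it follows that $|B(w,r)|\le Cr^{s+1}$. Since $a(q)\ge\rho_l^{s-1}$, the ball $B(w,4r)$ contains
$$(q-r,q+r)\times(-r\rho_l^{s-1},r\rho_l^{s-1}).$$
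Hence $|B(w,4r)|/|B(w,r)|\ge c(\rho_l/r)^{s-1}\to\infty$, while $w\to(1/3,0)$ and $r\to0$. ∎
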